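\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\epsilon}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\GFF}{\mathrm{GFF}}
\newcommand{\ZZ}{\mathrm Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rb}{\sqrt\beta}

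\title{Maximum and coupling of the sine-Gordon field\\ in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The centred maximum of the lattice approximation to the continuum sine-Gordon field on the two-dimensional torus is shown to have a randomly shifted Gumbel limit for every $0<\beta<8\pi$ and every coupling constant. This extends a theorem of Bauerschmidt and Hofstetter for $\beta<6\pi$, and the new range is the largest possible. We also find the limit of the full extremal process and identify the shift in terms of critical multiplicative chaos. In the same range, we couple the field to the Gaussian free field with a difference of H\"older regularity $2-\beta/4\pi$. This exponent is optimal for $\beta\ge4\pi$, and for $\beta>6\pi$ no coupling has a deterministically bounded difference.
\end{abstract}

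\section{Introduction and main results}

\subsection{Main results}

Let $\Omega=\mathbb T^2$ be the unit torus and $\Omega_\eps=\Omega\cap\eps\Z^2$, where $1/\eps$ is an integer. Let $\Delta^\eps f(x)=\eps^{-2}\sum_{y\sim x}(f(y)-f(x))$ and $A=-\Delta^\eps+1$. The Gaussian free field (GFF) $\nu^{\GFF_\eps}$ has density proportional to $\exp(-\frac12\eps^2\sum\varphi A\varphi)$. For $\beta>0$ and $z\in\R$, the regularised sine-Gordon field $\Phi^{\SG_\eps}$ has law
\begin{equation}
\nu^{\SG_\eps}(d\varphi)\propto e^{-v_0(\varphi)}\nu^{\GFF_\eps}(d\varphi),\qquad
v_0(\varphi)=\eps^2\sum_{x\in\Omega_\eps}2z\eps^{-\beta/4\pi}\cos(\rb\varphi(x)).
\end{equation}
Bauerschmidt and Hofstetter \cite{BH} determined the limit law of its maximum for $\beta<6\pi$, using a coupling with the GFF. They asked for a best possible coupling in the whole subcritical regime $\beta<8\pi$. We treat both the maximum and the coupling in this regime. Set
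\[
\alpha=\sqrt{8\pi},\qquad m_\eps=\frac1{\sqrt{2\pi}}\Big(2\log\frac1\eps-\frac34\log\log\frac1\eps\Big).
\]

\begin{theorem}\label{thm:max}
\textup{(i)} Let $0<\beta<8\pi$ and $z\in\R$. As $\eps\to0$,
\[
\max_{\Omega_\eps}\Phi^{\SG_\eps}-m_\eps\longrightarrow\frac1\alpha\Big(X+\log\ZZ^{\SG}(\Omega)+\log\frac{\bar c}{\alpha}\Big)\quad\text{in law}.
\]
Here $\ZZ^\SG$ is the random measure of Theorem~\ref{thm:ext}, $X$ is a standard Gumbel variable independent of it, and $\bar c>0$ is a universal constant.

\textup{(ii)} Let $\beta\ge8\pi$ and $z\ne0$. There is $\eta>0$ such that $\PP(\max_{\Omega_\eps}\Phi^{\SG_\eps}\le(1-\eta)m_\eps)\to1$. In particular, the conclusion of \textup{(i)} fails.
\end{theorem}

Part (i) follows from a description of all values near the maximum. For a lattice field $\varphi$, let
\[
\Xi(\varphi)=\sum_x\delta_{(x,\varphi(x)-m_\eps)},
\]
viewed as a measure on $\Omega\times(-\infty,\infty]$ with the vague topology. For a continuum field $\varphi$ with averages $\varphi_\delta(x)$ over circles of radius $\delta$, define the critical chaos
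\begin{equation}\label{e:chaos}
\ZZ(\varphi)=\lim_{\delta\to0}\sqrt{\log(1/\delta)}\;\delta^2e^{\alpha\varphi_\delta(x)}\,dx
\end{equation}
whenever the limit exists in probability. Finally, for a finite measure $Z$, let $\Pi_Z$ be the law of $\sum_i\sum_{y\in\Z^2}\delta_{(x_i,h_i-\psi_i(y))}$, where $(x_i,h_i,\psi_i)_i$ is a Poisson process with intensity
\[
\bar c\,Z(dx)\otimes e^{-\alpha h}dh\otimes\nu_{\rm cl}(d\psi).
\]
The constant $\bar c$ and the cluster law $\nu_{\rm cl}$ are those of the GFF (see Theorem~\ref{thm:BL}). Under $\nu_{\rm cl}$ one has $\psi\ge0$ and $\psi(0)=0$.

\begin{theorem}\label{thm:ext}
Let $0<\beta<8\pi$, $z\in\R$ and $\kappa>0$. Then $(\Phi^{\SG_\eps},\Xi(\Phi^{\SG_\eps}))$ converges in law to a pair $(\Phi^\SG,\Xi^\SG)$, with the first component in $H^{-\kappa}(\Omega)$. The measure $\ZZ^\SG=\ZZ(\Phi^\SG)$ exists and is almost surely finite and nonzero. Given $\Phi^\SG$, the law of $\Xi^\SG$ is $\Pi_{\ZZ^\SG}$.
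\end{theorem}

For the coupling we use the H\"older--Zygmund norms
\[
\|g\|_{\cC^s}=\sup_x|g(x)|+\sup_{x,\,y\neq0}\frac{|g(x+y)-2g(x)+g(x-y)|}{|y|^s},\qquad0<s<2,
\]
on $\Omega_\eps$ or $\Omega$. For $s\neq1$ they are equivalent to the usual H\"older norms. In a coupling of the two fields we write $\Phi^\Delta=\Phi^\SG-\Phi^\GFF$.

\begin{theorem}\label{thm:coupling}
Let $0<\beta<8\pi$, $z\in\R$ and $\gamma=2-\beta/4\pi$.

\textup{(i)} On each $\Omega_\eps$, and in the continuum, the sine-Gordon field and the GFF can be coupled so that $\E\|\Phi^\Delta\|_{\cC^\gamma}^p\le C_{p,\beta,z}$ for all $p<\infty$, uniformly in $\eps$.

\textup{(ii)} If $\beta\ge4\pi$ and $z\ne0$, then $\PP(\Phi^\Delta\in\cC^s)=0$ for every $s>\gamma$ and every coupling of the continuum fields.

\textup{(iii)} If $\beta>6\pi$ and $z\ne0$, there is no coupling of the continuum fields in which $\|\Phi^\Delta\|_\infty$ is bounded by a deterministic constant.
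\end{theorem}

For $\beta<6\pi$, the H\"older bounds of \cite[Theorem~1.2]{BH} hold with deterministic constants, which is more than (i) asserts. By (iii), that form of the result is false beyond $6\pi$. We do not know whether it holds at $\beta=6\pi$.

\begin{remark}
It follows from \eqref{e:chaos} that
\begin{equation}\label{e:Zshift}
\ZZ(\varphi+u)=e^{\alpha u}\,\ZZ(\varphi)\qquad\text{for continuous, possibly random, }u.
\end{equation}
Thus $\ZZ^\SG=e^{\alpha\Phi^\Delta}\ZZ(\Phi^\GFF)$ in the coupling (i). This formula for the shift, and the description of the full extremal process, were predicted in \cite[Remark~1.3]{BH}.
\end{remark}

\subsection{Literature}

For the lattice GFF, the law of the maximum was found by Bramson, Ding and Zeitouni \cite{BDZ}, and the extremal process by Biskup and Louidor \cite{BL18,BL20}; see also \cite{BGL}. The results closest to ours are those of \cite{BH} and of Hofstetter \cite{Hof}, who proved that the extreme local maxima of the sine-Gordon field converge to a Cox process. Both require $\beta<6\pi$. The maximum of the $P(\phi)_2$ field is treated in \cite{BGH}.

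The existence of a continuum sine-Gordon measure for $\beta<8\pi$ is not new. Ultraviolet stability goes back to \cite{BGN,NRS,DH}. Constructions for all subcritical $\beta$ and all $z$ are due to Pelai\v c \cite{Pel} and to Bonnefont, Rajam\"aki and Vargas \cite{BRV}. Radu \cite{Radu} extended the log-Sobolev inequality of \cite{BB} to this range. Forward-backward SDEs, which represent the field as a GFF plus a drift, reach $\beta<6\pi$ in \cite{GM} and $\beta<48\pi/7$ in Meyer's work \cite{Meyer}. The latter also renormalises the perturbation series for all $\beta<8\pi$. Singularity with respect to the GFF for $\beta\ge4\pi$ is shown in \cite{GM}, and Theorem~\ref{thm:coupling}(ii) is a quantitative counterpart. Our proofs do not rely on any of these results about the sine-Gordon model.

We do borrow several ideas.
\begin{itemize}
\item The Polchinski flow and its SDE are used as in \cite{BK,BB,BH}, and approximate solutions of the flow as in \cite{GM,Meyer}. The remainder is put into a density, as in \cite{BG,LRV,BRV}.
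\item Charged terms are estimated by complex translation, as in \cite{DH}. Neutral terms are estimated by parity, as in \cite{Meyer,BRV}. The separation of small and large fields goes back to \cite{BGN,NRS}.
\item The Cameron--Martin argument of Section~\ref{sec:max} is modelled on the joint convergence in \cite{BGL}.
\item The proof of Theorem~\ref{thm:max}(ii) adapts the strategy of Garban and Sep\'ulveda \cite{GS} for the integer-valued GFF.
\end{itemize}

\subsection{Outline}

Beyond $6\pi$, the terms of the renormalised potential have gradients that grow with the field. In Section~\ref{sec:V} we show that each term is a local entire function of exponential type. We then switch these terms off, locally in space, where the field gradient exceeds a slowly growing threshold. The resulting potential has a deterministically bounded drift. It fails to solve the Polchinski equation by an error which is negligible on small fields and is paid for by Gaussian concentration on large fields.

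In Section~\ref{sec:coupling} we deduce that the sine-Gordon field is a GFF plus a bounded H\"older function, after a change of measure whose density has all moments. We then derive the coupling. Section~\ref{sec:max} treats the extremes, and Section~\ref{sec:sharp} proves the three negative statements.

\subsection{Notation}

We put $b=\beta/4\pi$ and $\gamma=2-b$, and assume $\beta<8\pi$ except in Section~\ref{sec:super}. We set $\Omega_0=\Omega$ and usually omit the index $\eps\ge0$. On $\Omega_\eps$, $\int dx$ means $\eps^2\sum_x$. This defines the inner product $\langle\cdot,\cdot\rangle$, the measure $|S|$ of a set, and the kernels of operators. Lattice fields are regarded as piecewise constant functions on $\Omega$ when convergence in $H^{-\kappa}$ is discussed.

The $\ell^1$ distance on the torus is $|x-y|$. The array of $j$-fold difference quotients in the directions $\pm e_1,\pm e_2$ (derivatives if $\eps=0$) is $\partial^j$. Derivatives with respect to the field are $D$ and $\nabla$. We say that $f_\eps\to f$ \emph{smoothly} if $\max_{\Omega_\eps}|\partial^jf_\eps-\partial^jf|\to0$ for every $j$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $\beta$, $z$ and fixed orders, but not on $\eps$, the scales or the field.

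\section{The approximate renormalised potential}\label{sec:V}

\subsection{Decomposed Gaussian free field}

Our scale parameter $t$ is a length, and we write $\bar t=t\vee\eps$. The following finite range decomposition is that of \cite{Bau}. A proof is included in Appendix~\ref{app}.

\begin{lemma}\label{lem:cov}
There are translation invariant operators $\dot c_t\geq0$, continuous in $t>0$, such that $c_{s,t}=\int_s^t\dot c_r\,dr$ satisfies $c_{0,\infty}=A^{-1}$ and the following hold.
\begin{itemize}
\item[\textup{(i)}] $\dot c_t(x)=0$ for $|x|>3t$.
\item[\textup{(ii)}] The Fourier multiplier of $\dot c_t$ is $O_p(\bar t(1+\bar t(1+|k|))^{-p})$ for every $p$. In particular, $|\partial^j\dot c_t|\lesssim\bar t^{-1-j}$ for $t\le1$.
\item[\textup{(iii)}] $c_{t,\infty}(x)=-\frac1{2\pi}\log(\bar t\vee|x|)+O(1)$ for $0\le t\le1$.
\item[\textup{(iv)}] As $\eps\to0$, the multiplier of $\dot c_t^\eps$ converges pointwise to that of $\dot c_t^0$, and $c^\eps_{0,\infty}(0)+\frac1{2\pi}\log\eps$ converges.
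\end{itemize}
\end{lemma}

Let $W$ be a white noise on $\Omega\times(0,\infty)$. For $\eps>0$ we average it over the lattice cells. Set
\[
q_t=\dot c_t^{1/2},\qquad\Phi_t=\int_t^\infty q_s\,dW_s,\qquad\zeta_{s,t}=\Phi_s-\Phi_t .
\]
Then $\Phi_0$ is the GFF. Time runs from $\infty$ down to $0$, and $\cF^t$ is generated by $W$ on $\Omega\times[t,\infty)$. By (ii), (iv) and the Sobolev inequality, $\Phi^\eps_t\to\Phi_t^0$ smoothly in probability for each $t>0$. Likewise $\Phi_0^\eps\to\Phi_0^0$ in probability in $H^{-\kappa}$.

Let $\xi_t$ be a centred Gaussian field with covariance $\dot c_t$, and write
\[
\Delta_{\dot c_t}F=\E\,D^2F[\xi_t,\xi_t],\qquad(\nabla F,\nabla G)_{\dot c_t}=\E\big(DF[\xi_t]\,DG[\xi_t]\big).
\]
For $\eps>0$, the Gaussian average of the cosine has coefficient
\begin{equation}\label{e:zt}
z_t=z\eps^{-b}e^{-\beta c_{0,t}(0)/2}=z_\infty e^{\beta c_{t,\infty}(0)/2}.
\end{equation}
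By (iv), $z_\infty$ converges to a positive multiple of $z$, so the last expression also defines $z_t$ for $\eps=0$. By (iii), $|z_t|\asymp|z|\bar t^{\gamma-2}$ for $t\le1$.

For $t\le1$ let $\omega_t(x)=(1+|x|/\bar t)^{-1}$. We use three local seminorms:
\begin{align*}
\|\varphi\|_{x,t,R}&=\sup_{|y-x|\le R\bar t}\big(|\operatorname{Im}\varphi(y)|+\bar t|\partial\varphi(y)|\big),\\
N_t(x,\varphi)&=\Big(\sum_{j=1}^3\bar t^{2j-2}\int\omega_t(x-y)^{10}|\partial^j\varphi(y)|^2dy\Big)^{1/2},\\
|f|_{x,t}&=\sup_y\ \omega_t(x-y)^3\sum_{j=0}^3\bar t^j|\partial^jf(y)|.
\end{align*}
The Sobolev inequality on boxes of side of order $\bar t$ gives, for real $\varphi$,
\begin{equation}\label{e:sob}
\|\varphi\|_{x,t,R}\lesssim_RN_t(x,\varphi)\lesssim|\varphi|_{x,t}.
\end{equation}
For $s\le1$ and $s\le t\le\infty$, Lemma~\ref{lem:cov}(ii) gives $\E|\partial^j\zeta_{s,t}(x)|^2\lesssim\bar s^{-2j}$ when $j\ge1$. Hence $\E N_s(x,\zeta_{s,t})^2\lesssim1$. Fernique's theorem gives the first of the following bounds. The other two hold for $t\le1$ by Lemma~\ref{lem:cov}(i)--(ii) and the Sobolev inequality:
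\begin{equation}\label{e:gauss}
\E e^{cN_s(x,\zeta_{s,t})^2}\lesssim1,\qquad\E|\xi_t|_{x,t}^2\lesssim\bar t^{-1},\qquad
|\partial^k\dot c_t(y-\cdot)|_{x,t}\lesssim\bar t^{-1-k}\omega_t(x-y)^3 .
\end{equation}

\subsection{Statement of estimates}

Define the threshold and the large field set by
\[
M_t=\big(1+\log(1/\bar t)\big)^{3/4},\qquad\cL_t(\varphi)=\{x:N_t(x,\varphi)>M_t\}.
\]
The exponent $3/4$ is chosen so that, for all $C,c,\delta,K>0$,
\begin{equation}\label{e:M}
e^{CM_t}\lesssim\bar t^{-\delta},\qquad e^{-cM_t^2}\lesssim\bar t^K .
\end{equation}

\begin{theorem}\label{thm:V}
Fix $n\ge2$. For $\eps\ge0$ and $0<t\le1$ there are real functions $V_t$ and $\cE_t$ of a smooth real field, and constants $e_t$, with the following properties. Write $\Gamma_t=\dot c_t\nabla V_t$.
\begin{itemize}
\item[\textup{(i)}] $|V_t|\lesssim\bar t^{\gamma-2}$, and for every $k\ge0$,
\[
\|\partial^k\Gamma_t(\varphi)\|_\infty\lesssim\bar t^{\gamma-1-k},\qquad
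\|\partial^k\Gamma_t(\varphi)-\partial^k\Gamma_t(\varphi')\|_\infty\lesssim\bar t^{\gamma-1-k}\|\varphi-\varphi'\|_{C^3}.
\]
\item[\textup{(ii)}] For $\eps>0$, $V_t$ is smooth in $\varphi$, continuous and piecewise $C^1$ in $t\in[0,1]$, and
\[
V_0=v_0,\qquad\partial_tV_t-\tfrac12\Delta_{\dot c_t}V_t+\tfrac12(\nabla V_t,\nabla V_t)_{\dot c_t}=\cE_t-e_t .
\]
\item[\textup{(iii)}] $|\cE_t(\varphi)|\lesssim\bar t^{n\gamma-3}+\bar t^{\gamma-3}|\cL_t(\varphi)|$.
\item[\textup{(iv)}] If $t>0$ and $\varphi_\eps\to\varphi$ smoothly, then $V_t^\eps(\varphi_\eps)\to V_t^0(\varphi)$, $\cE_t^\eps(\varphi_\eps)\to\cE^0_t(\varphi)$, and $\Gamma_t^\eps(\varphi_\eps)\to\Gamma_t^0(\varphi)$ smoothly.
\end{itemize}
\end{theorem}

\subsection{Perturbation theory}

We say that a function $F$ on $C^1(\Omega_\eps;\mathbb C)$ has \emph{size $K$ at $(x,t)$} if it is entire and
\[
|F(\varphi)|\le Ke^{a\|\varphi\|_{x,t,R}}.
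\]
Here $a,R\ge1$ are constants which may increase from line to line, but depend only on $\beta$ and the order of the expansion. Cauchy's estimate on a polydisc then gives
\begin{equation}\label{e:cauchy}
|D^kF(\varphi)[f_1,\dots,f_k]|\lesssim Ke^{a\|\varphi\|_{x,t,R}}\prod_{i=1}^k\ \sup_{|y-x|\le R\bar t}\big(|f_i(y)|+\bar t|\partial f_i(y)|\big).
\end{equation}
We say that $F$ has \emph{charge} $\sigma\in\Z$ if $F(\varphi+u)=e^{i\sigma\rb u}F(\varphi)$ for all constants $u\in\mathbb C$. If $F$ is a finite sum of such functions, its part $F^{[\sigma]}$ of charge $\sigma$ is a Fourier coefficient of $\R\ni u\mapsto F(\varphi+u)$. Hence $F^{[\sigma]}$ also has size $K$.

\begin{lemma}\label{lem:contract}
Let $0<s\le t\le1$. Let $F$ be even, of size $K$ at $(x,s)$, and a sum of functions with charges in $[-n,n]$. Then
\[
\mathcal T_{s,t}F(\varphi)=\E F(\varphi+\zeta_{s,t})-\E F^{[0]}(\zeta_{s,t})
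\]
has size $O(K(\bar s/\bar t)^b)$ at $(x,t)$.
\end{lemma}

\begin{proof}
Write $\zeta=\zeta_{s,t}$ and $c=c_{s,t}$. By \eqref{e:sob}--\eqref{e:gauss}, $\E e^{a\|\zeta\|_{x,s,R}}\lesssim1$. Note also that $\|\varphi\|_{x,s,R}\le\|\varphi\|_{x,t,R}$.

\emph{Charged parts.} Let $\sigma\ne0$ and $g=\sigma\rb\,c(x-\cdot)$. The Cameron--Martin formula gives
\[
\E F^{[\sigma]}(\varphi+\zeta)=\E\Big[F^{[\sigma]}(\varphi+\zeta+wg)\,e^{-w\sigma\rb\zeta(x)-w^2\sigma^2\beta c(0)/2}\Big]
\]
for real $w$, and hence for complex $w$ since the right side is entire. Take $w=i$ and extract the constant $ig(x)$ from the argument, which produces the factor $e^{-\sigma^2\beta c(0)}$. Thus
\[
|\E F^{[\sigma]}(\varphi+\zeta)|\le e^{-\sigma^2\beta c(0)/2}\,\E\big|F^{[\sigma]}\big(\varphi+\zeta+i(g-g(x))\big)\big|.
\]
Since $|\partial c|\lesssim1/\bar s$, we have $\|i(g-g(x))\|_{x,s,R}\lesssim1$. By Lemma~\ref{lem:cov}(iii), $e^{-\beta c(0)/2}\lesssim(\bar s/\bar t)^b$. This gives the claimed bound.

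\emph{Neutral part.} The function $G(\varphi)=\E F^{[0]}(\varphi+\zeta)$ is even, invariant under adding constants, and of size $O(K)$ at $(x,s)$. Let $\psi=\varphi-\varphi(x)$. For $|w|\le\bar t/\bar s$,
\[
\|w\psi\|_{x,s,R}\le|w|(R+1)\bar s\sup_{|y-x|\le R\bar s}|\partial\varphi(y)|\le(R+1)\|\varphi\|_{x,t,R}.
\]
The entire function $w\mapsto G(w\psi)-G(0)$ is even, so it vanishes to second order at $0$. Schwarz's lemma gives
\[
|G(\varphi)-G(0)|\lesssim K(\bar s/\bar t)^2e^{a(R+1)\|\varphi\|_{x,t,R}},
\]
and this suffices because $b<2$.
\end{proof}

Set $U_t^1(x,\varphi)=2z_t\cos(\rb\varphi(x))$. With $V_t^j(\varphi)=\int U_t^j(x,\varphi)\,dx$, define for $j\ge2$
\begin{equation}\label{e:rec}
B_t^j(x,\varphi)=-\frac12\sum_{i=1}^{j-1}DU_t^i(x,\varphi)\big[\dot c_t\nabla V_t^{j-i}(\varphi)\big],\qquad
U_t^j(x,\cdot)=\int_0^t\mathcal T_{s,t}B_s^j(x,\cdot)\,ds.
\end{equation}
For $\eps=0$ as well as $\eps>0$, the gradient is understood as
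\begin{equation}\label{e:grad}
\dot c_t\nabla V_t^i(\varphi)(y)=\int DU_t^i(x',\varphi)[\dot c_t(y-\cdot)]\,dx'.
\end{equation}

\begin{proposition}\label{prop:pert}
For $t\le1$, the functions $U_t^j(x,\cdot)$ and $B_t^j(x,\cdot)$ are well defined, even, translation covariant, real on real fields, and have charges in $[-j,j]$. Their sizes at $(x,t)$ are $O(\bar t^{j\gamma-2})$ and $O(\bar t^{j\gamma-3})$, respectively.
\end{proposition}

\begin{proof}
The claim for $U^1$ follows from \eqref{e:zt}, and the symmetries are preserved by \eqref{e:rec}. Assume the bounds for orders below $j$. By \eqref{e:cauchy} and the finite range of $\dot c_t$, the integrand in \eqref{e:grad} vanishes unless $|x'-y|\lesssim\bar t$. Hence, for $i<j$,
\begin{equation}\label{e:gradbd}
|\partial^k\dot c_t\nabla V_t^i(\varphi)(y)|\lesssim\bar t^{2}\cdot\bar t^{i\gamma-2}\cdot\bar t^{-1-k}e^{a\|\varphi\|_{y,t,R}}=\bar t^{i\gamma-1-k}e^{a\|\varphi\|_{y,t,R}}.
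\end{equation}
Another application of \eqref{e:cauchy} gives the size of $B^j_t$. By Lemma~\ref{lem:contract}, the size of $U_t^j$ is at most a constant times
\begin{equation}\label{e:dom}
\int_0^t\bar s^{j\gamma-3}(\bar s/\bar t)^{2-\gamma}ds=\bar t^{\gamma-2}\int_0^t\bar s^{(j-1)\gamma-1}ds\lesssim\bar t^{j\gamma-2},
\end{equation}
because $(j-1)\gamma>0$.
\end{proof}

Let $\cU_t=\sum_{j=2}^nU_t^j$ and $\cB_t=\sum_{j=2}^nB_t^j$. For $\eps>0$, differentiating \eqref{e:zt} and \eqref{e:rec} in $t$ gives
\begin{equation}\label{e:linear}
(\partial_t-\tfrac12\Delta_{\dot c_t})U_t^1=0,\qquad(\partial_t-\tfrac12\Delta_{\dot c_t})\cU_t=\cB_t-e_t,
\end{equation}
where $e_t$ depends on neither $x$ nor $\varphi$. Since $\cU_t^{[0]}(x,0)=0$ for all $t$, taking the neutral part at $\varphi=0$ yields
\[
e_t=\cB_t^{[0]}(x,0)+\tfrac12\Delta_{\dot c_t}\cU_t^{[0]}(x,0).
\]
We use this formula to define $e_t$ for $\eps=0$. By \eqref{e:gauss} and \eqref{e:cauchy}, $|e_t|\lesssim\bar t^{2\gamma-3}$.

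\subsection{Large field cutoff: proof of Theorem~\ref{thm:V}(i)--(iii)}

Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For real $\varphi$ set
\[
\chi_t(x,\varphi)=\chi\big(N_t(x,\varphi)^2/M_t^2\big),\qquad\hat U_t=U_t^1+\chi_t\,\cU_t,\qquad V_t(\varphi)=\int\hat U_t(x,\varphi)\,dx .
\]
As $N_t^2$ is a quadratic form, \eqref{e:sob} gives $|D^k\chi_t[f_1,\dots,f_k]|\lesssim\prod_i|f_i|_{x,t}$. Also $|\partial_t\chi_t|\lesssim1/\bar t$, because $|\partial_t\omega_t|\le\omega_t/\bar t$ and $|\partial_tM_t|\le M_t/\bar t$. On the support of $\chi_t(x,\cdot)$ we have $\|\varphi\|_{x,t,R}\lesssim_RM_t$ for every $R$. By \eqref{e:M}, all factors $e^{a\|\varphi\|_{x,t,R}}$ are then $O(\bar t^{-\gamma/2})$. So for all real $\varphi$ and $k\le2$,
\begin{equation}\label{e:cut}
|D^k(\chi_t\cU_t)[f_1,\dots,f_k]|\lesssim\bar t^{3\gamma/2-2}\prod_i|f_i|_{x,t},\qquad
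|D^k\hat U_t[f_1,\dots,f_k]|\lesssim\bar t^{\gamma-2}\prod_i|f_i|_{x,t}.
\end{equation}
Insert this into the analogue of \eqref{e:grad} for $V_t$, and use \eqref{e:gauss} and $\int\omega_t^3\lesssim\bar t^2$. This proves (i), and also
\begin{equation}\label{e:leading}
\|\Gamma_t(\varphi)-\dot c_t\nabla V_t^1(\varphi)\|_\infty\lesssim\bar t^{3\gamma/2-1}.
\end{equation}

For all $\eps\ge0$, define $\cE_t(\varphi)=\int E_t(x,\varphi)\,dx$, where
\begin{equation}\label{e:E}
E_t=\chi_t\cB_t+(1-\chi_t)e_t+\cU_t\,(\partial_t-\tfrac12\Delta_{\dot c_t})\chi_t-(\nabla\chi_t,\nabla\cU_t)_{\dot c_t}+\tfrac12D\hat U_t[\Gamma_t].
\end{equation}
Then (ii) follows from \eqref{e:linear}, the product rule, and $\cU_0=0$.

It remains to prove (iii). Write $\cL=\cL_t(\varphi)$. By the preceding bounds, every term of \eqref{e:E} is $O(\bar t^{3\gamma/2-3})$. So the integral over $x\in\cL$ is $O(\bar t^{\gamma-3}|\cL|)$.

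Now let $x\notin\cL$. Then $\chi_t(x,\varphi)=1$ and all derivatives of $\chi_t$ vanish. Put $\Gamma'_t=\sum_{j\le n}\dot c_t\nabla V_t^j$. By \eqref{e:rec},
\[
E_t(x,\varphi)=\frac12\sum_{\substack{i,j\le n\\i+j>n}}DU_t^i(x,\varphi)[\dot c_t\nabla V_t^j]+\frac12\sum_{i\le n}DU_t^i(x,\varphi)[\Gamma_t-\Gamma'_t].
\]
The first sum is $O(\bar t^{(n+1)\gamma-3}e^{CM_t})=O(\bar t^{n\gamma-3})$, by \eqref{e:cauchy} and \eqref{e:gradbd}. The second involves $\Gamma_t-\Gamma_t'$ only at points $y$ with $|y-x|\lesssim\bar t$, where
\[
(\Gamma_t-\Gamma_t')(y)=\int_{\cL}\big(D(\chi_t\cU_t)-D\cU_t\big)(x',\varphi)[\dot c_t(y-\cdot)]\,dx'.
\]
The term $D(\chi_t\cU_t)$ is bounded by \eqref{e:cut}. The term $D\cU_t$ vanishes unless $|x'-x|\lesssim\bar t$. In that case $\|\varphi\|_{x',t,R}\lesssim N_t(x,\varphi)\le M_t$, so it obeys the same bound. Therefore
\[
\bar t^k|\partial^k(\Gamma_t-\Gamma_t')(y)|\lesssim\bar t^{3\gamma/2-3}\int_{\cL}\omega_t(x-x')^3dx',\qquad k=0,1.
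\]
The second sum is thus $O(\bar t^{5\gamma/2-5}\int_\cL\omega_t(x-x')^3dx')$. Its integral over $x$ is $O(\bar t^{5\gamma/2-3}|\cL|)$, which proves (iii). \qed

\subsection{Lattice convergence: proof of Theorem~\ref{thm:V}(iv)}

We show by induction that $U_t^{j,\eps}(x_\eps,\varphi_\eps)\to U_t^{j,0}(x,\varphi)$ whenever $t>0$, $x_\eps\to x$, and the complex fields $\varphi_\eps$ converge smoothly to $\varphi$. For $j=1$ this is Lemma~\ref{lem:cov}(iv).

Suppose it holds for orders below $j$. By Cauchy's formula and dominated convergence, derivatives in smoothly convergent directions converge too. Since $\dot c_t^\eps\to\dot c_t^0$ smoothly, \eqref{e:grad} converges smoothly. Hence $B^j_t$ converges, and so does its neutral part. For $0<s<t$, the fields $\zeta_{s,t}$ converge smoothly in probability, and \eqref{e:gauss} gives uniform integrability. So $\mathcal T_{s,t}B_s^j$ converges. The $s$-integral converges because the integrand in \eqref{e:dom} is $O_t(1+s^{\gamma-1})$ uniformly in $\eps$. This completes the induction.

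The cutoff $\chi_t$ and its derivatives converge by their explicit form. The operations $\Delta_{\dot c_t}$ and $(\cdot,\cdot)_{\dot c_t}$ are expectations over $\xi_t$, which can be realised so as to converge smoothly in probability. Dominated convergence in the formulas for $V_t$, $\Gamma_t$, $e_t$ and $\cE_t$ now gives (iv). \qed

\section{Coupling of the sine-Gordon field with the GFF}\label{sec:coupling}

\subsection{The shifted field}

Fix $n$ with $n\gamma\ge3$. For $\eps\ge0$, let $\Psi$ solve
\begin{equation}\label{e:sde}
\Psi_t=\Phi_t+\Theta_t,\qquad\Theta_t=-\int_{t\wedge1}^1\Gamma_s(\Psi_s)\,ds .
\end{equation}
On every interval $[t,1]$ with $t>0$, this is a pathwise ODE for $\Theta$ whose drift is bounded in each $C^k$ and Lipschitz in $C^3$. It has a unique adapted solution. Since $\|\Gamma_s\|_\infty\lesssim\bar s^{\gamma-1}$ is integrable, $\Theta_t$ extends continuously to $t=0$. Define
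\[
Y_t=\int_0^t\cE_s(\Psi_s)\,ds,\qquad\cR=\frac{e^{Y_1-V_1(\Phi_1)}}{\E e^{Y_1-V_1(\Phi_1)}},\qquad d\QQ=\cR\,d\PP .
\]

\begin{proposition}\label{prop:shift}
The following hold uniformly in $\eps\ge0$ and $0\le s\le t\le1$.
\begin{itemize}
\item[\textup{(i)}] With deterministic constants, $\|\Theta_0\|_{\cC^\gamma}\lesssim1$, $\|\Theta_s-\Theta_t\|_\infty\lesssim\bar t^\gamma$ and $\|\partial^k\Theta_t\|_\infty\lesssim\bar t^{-k}$.
\item[\textup{(ii)}] $\|Y_t\|_{L^2(\PP)}\lesssim\bar t^{n\gamma-2}$. For every $p<\infty$, $\E e^{p|Y_1|}\lesssim_p1$ and $\E\cR^p\lesssim_p1$.
\item[\textup{(iii)}] For $\eps>0$, the law of $\Psi_0$ under $\QQ$ is $\nu^{\SG_\eps}$.
\item[\textup{(iv)}] As $\eps\to0$, $\max_{\Omega_\eps}|\Theta_0^\eps-\Theta_0^0|\to0$ in probability and $\cR^\eps\to\cR^0$ in $L^1(\PP)$.
\end{itemize}
\end{proposition}

In particular $\Phi^{\SG_\eps}$ converges in law in $H^{-\kappa}$. Its limit $\Phi^\SG$ has the law of $\Psi_0^0$ under $\QQ^0$, and $\QQ^0$ is equivalent to $\PP$.

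The main step is to control the volume of the large field set.

\begin{lemma}\label{lem:large}
For $0<t\le1$ let $\mathcal N_t=\bar t^{-2}|\{x:N_t(x,\Phi_t)>M_t/2\}|$. Then $\E\mathcal N_t\lesssim_K\bar t^K$ and $\E e^{p\mathcal N_t}\lesssim_p1$ for all $K,p>0$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{e:gauss} and \eqref{e:M}. For the second, let
\[
G(\varphi)=\Big(\bar t^{-2}\int\big(N_t(x,\varphi)-M_t/4\big)_+^2dx\Big)^{1/2}.
\]
The same two estimates give $\E G(\Phi_t)^2\lesssim1$. The multiplier of $c_{t,\infty}$ is $O((1+|k|)^{-2}(1+\bar t|k|)^{-4})$. Therefore, for $f$ in the Cameron--Martin space of $\Phi_t$,
\begin{equation}\label{e:lip}
|G(\varphi+f)-G(\varphi)|^2\le\bar t^{-2}\!\int N_t(x,f)^2dx\lesssim\sum_{j=1}^3\bar t^{2j-2}\|\partial^jf\|_2^2\lesssim\langle f,c_{t,\infty}^{-1}f\rangle .
\end{equation}
By Gaussian concentration, $\E e^{cG(\Phi_t)^2}\lesssim1$ for some $c>0$. Since $\mathcal N_t\le16G(\Phi_t)^2/M_t^2$, the claim follows when $M_t^2\ge16p/c$. Otherwise $\bar t$ is bounded below in terms of $p$, and $\mathcal N_t\le\bar t^{-2}$ suffices.
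\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
(i) Integrate the bounds of Theorem~\ref{thm:V}(i). In particular, second differences of $\Theta_0$ with step $|y|\ge\eps$ are bounded by a constant times
\[
\int_0^1\bar t^{\gamma-1}\big(1\wedge|y|^2/\bar t^2\big)\,dt\lesssim|y|^\gamma .
\]

(ii) By (i), $N_t(x,\Theta_t)\lesssim1$. So $\bar t^{-2}|\cL_t(\Psi_t)|\le\mathcal N_t$, except when $\bar t$ is bounded below by a constant. Theorem~\ref{thm:V}(iii) gives
\[
|\cE_t(\Psi_t)|\lesssim\bar t^{n\gamma-3}+\bar t^{\gamma-1}\mathcal N_t .
\]
The $L^2$ bound follows from $\E\mathcal N_t^2\le\bar t^{-2}\E\mathcal N_t$ and Lemma~\ref{lem:large}. The measure $\bar t^{\gamma-1}dt$ on $[0,1]$ has mass of order one. Jensen's inequality for this measure and Lemma~\ref{lem:large} give the exponential moments. The bound on $\cR$ follows since $V_1$ is bounded.

(iii) Let $\cM=\int_0^1\langle q_t\nabla V_t(\Psi_t),dW_t\rangle$. For fixed $\eps>0$ its quadratic variation $\langle\cM\rangle$ is bounded. Let $d\PP'=e^{\cM-\langle\cM\rangle/2}d\PP$. By Girsanov's theorem, the law of $\Psi$ under $\PP'$ is that of $\Phi$ under $\PP$. It\^o's formula, with $t$ decreasing from $1$ to $0$, gives
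\[
v_0(\Psi_0)=V_1(\Phi_1)+\cM+\int_0^1\Big(-\partial_tV_t+\tfrac12\Delta_{\dot c_t}V_t-(\nabla V_t,\nabla V_t)_{\dot c_t}\Big)(\Psi_t)\,dt .
\]
By Theorem~\ref{thm:V}(ii), this means that
\begin{equation}\label{e:girs}
e^{-v_0(\Psi_0)}\,d\PP'=\exp\Big(Y_1-V_1(\Phi_1)-\int_0^1e_t\,dt\Big)\,d\PP .
\end{equation}
Normalising both sides proves (iii).

(iv) Fix $t_0>0$. Let $\|\cdot\|$ be the $C^3(\Omega_\eps)$ norm, with continuum functions restricted to $\Omega_\eps$. For $t\ge t_0$,
\[
\|\Theta^\eps_t-\Theta^0_t\|\le C_{t_0}\int_t^1\|\Theta^\eps_s-\Theta^0_s\|\,ds+\int_{t_0}^1\|\Gamma^\eps_s(\Phi^\eps_s+\Theta^0_s)-\Gamma^0_s(\Phi^0_s+\Theta^0_s)\|\,ds .
\]
The last integrand is bounded, and tends to zero in probability by Theorem~\ref{thm:V}(iv). Gronwall's inequality and the uniform bounds on higher derivatives show that $\Psi^\eps_t\to\Psi^0_t$ smoothly in probability for every $t>0$. Hence $V_1(\Phi_1)$ and $Y_1-Y_{t_0}$ converge in probability. Now let $t_0\to0$, using (i) and (ii). The moment bounds in (ii) upgrade the convergence of $\cR^\eps$ to $L^1$.
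\end{proof}

\subsection{Removing the density: proof of Theorem~\ref{thm:coupling}(i)}

Let $\eps>0$, and let $v_t=-\log\E e^{-v_0(\cdot+\zeta_{0,t})}$ be the exact renormalised potential. Under $\PP'$, the process $e^{-v_t(\Psi_t)}$ is a martingale, and $d\QQ\propto e^{-v_0(\Psi_0)}d\PP'$. A second application of Girsanov's theorem shows that
\[
d\widetilde W_t=dW_t-u_t\,dt,\qquad u_t=q_t\big(\mathbf 1_{t\le1}\nabla V_t-\nabla v_t\big)(\Psi_t),
\]
is a white noise under $\QQ$. Moreover,
\begin{equation}\label{e:exact}
\Psi_t=\int_t^\infty q_s\,d\widetilde W_s-\int_t^\infty\dot c_s\nabla v_s(\Psi_s)\,ds .
\end{equation}
We couple $\Phi^{\SG_\eps}=\Psi_0$ with $\Phi^{\GFF_\eps}=\int_0^\infty q_s\,d\widetilde W_s$ under $\QQ$. Then
\[
\Phi^\Delta=\Theta_0+\int_0^\infty q_su_s\,ds .
\]
Equation \eqref{e:exact} is the SDE of \cite{BH} for our covariance decomposition. For fixed $\eps$ its drift has an integrable Lipschitz constant, so its solution is unique. The law of the coupling therefore does not depend on $n$, and we may choose $n$ according to the moment that we estimate.

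Put $\cH_t=\int_0^t\|u_s\|_2^2\,ds$ and $\cR_t=\E[\cR\,|\,\cF^t]$. Then
\[
\log(\cR/\cR_t)=\int_0^t\langle u_s,d\widetilde W_s\rangle+\tfrac12\cH_t .
\]
For $t\le1$, the variable $\cR e^{-Y_t}$ is $\cF^t$-measurable. Jensen's inequality gives $\log(\cR/\cR_t)\le Y_t-\E[Y_t\,|\,\cF^t]$, and hence
\begin{equation}\label{e:ent}
\E_\QQ\cH_t\le4\|\cR\|_{L^2(\PP)}\|Y_t\|_{L^2(\PP)}\lesssim\bar t^{n\gamma-2}.
\end{equation}
Next, with $I=\int_0^\infty\langle u_s,d\widetilde W_s\rangle$, we have $e^{\cH_\infty/16}=\cR^{1/4}\,(e^{-I/2-\cH_\infty/8})^{1/2}$. The bracket is a stochastic exponential, so the Cauchy--Schwarz inequality gives
\[
\E_\QQ e^{\cH_\infty/16}\le(\E\cR^{3/2})^{1/2}\lesssim1.
\]
Together with \eqref{e:ent}, this yields for $p\ge1$
\[
\E_\QQ\cH_t^p\le(\E_\QQ\cH_t)^{1/2}(\E_\QQ\cH_\infty^{2p-1})^{1/2}\lesssim_p\bar t^{(n\gamma-2)/2}.
\]

By Lemma~\ref{lem:cov}(ii), $\|q_su_s\|_{C^2}\lesssim\bar s^{-5/2}\|u_s\|_2$ for $s\le1$, and $\|q_su_s\|_{C^2}\lesssim s^{-1}\|u_s\|_2$ for $s\ge1$. Splitting into dyadic intervals,
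\[
\Big\|\int_0^\infty q_su_s\,ds\Big\|_{C^2}\lesssim\cH_\infty^{1/2}+\sum_{j\ge0:\ 2^{-j}\ge\eps}4^j\,\cH_{2^{-j}}^{1/2}.
\]
If $n\gamma-2\ge12p$, the right side is bounded in $L^{2p}(\QQ)$ uniformly in $\eps$. With Proposition~\ref{prop:shift}(i), this proves the theorem on the lattice.

After interpolating $\Phi^\Delta$, the pairs $(\Phi^{\GFF_\eps},\Phi^\Delta)$ are tight in $H^{-\kappa}\times C(\Omega)$. Any subsequential limit couples the continuum fields, and it inherits the moment bounds by Fatou's lemma. \qed

\section{Convergence in law of the maximum}\label{sec:max}

We show that the extremal process of the GFF converges jointly with the noise $W$. Such a statement survives both the shift and the change of measure of Proposition~\ref{prop:shift}.

\subsection{The required GFF result}

Let $\Lambda=(0,1)^2$, regarded as an open subset of $\Omega$. Let $h_\eps$ be the centred Gaussian field on $\Lambda\cap\eps\Z^2$ with covariance $(-\Delta^\eps_\Lambda)^{-1}$, where $\Delta^\eps_\Lambda$ is the Dirichlet Laplacian. Let $h$ be its continuum counterpart.

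\begin{theorem}[Biskup--Louidor]\label{thm:BL}
The limit $\ZZ(h)$ in \eqref{e:chaos} exists in probability, vaguely on $\Lambda$, and it is almost surely finite and nonzero. There are $\bar c$ and $\nu_{\rm cl}$ such that $\Xi(h_\eps)$ converges in law, vaguely on $\Lambda\times(-\infty,\infty]$, to a point process with law $\E\,\Pi_{\ZZ(h)}$.
\end{theorem}

The convergence of the process is proved in \cite{BL18}, and the intensity is identified in \cite[Theorem~2.9]{BL20}. The convergence in \eqref{e:chaos} comes from \cite{DRSV,JS,Pow}. The combined statement is in \cite[Sections~1--2]{BGL}. The field there is twice ours, and its variance normalisation multiplied by the squared conformal radius is our factor $\delta^2$.

For a continuous function $u$, let $\tau_u$ move each point $(x,y)$ to $(x,y+u(x))$. The map $(u,\Xi)\mapsto\tau_u\Xi$ is continuous for locally uniform convergence of $u$. By the form of the Poisson intensity,
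\begin{equation}\label{e:tau}
\tau_u\ \text{maps}\ \Pi_Z\ \text{to}\ \Pi_{e^{\alpha u}Z}.
\end{equation}

\subsection{Joint convergence with the noise}

\begin{proposition}\label{prop:stable}
The measure $\ZZ(\Phi_0^0)$ exists on $\Omega$ and is almost surely finite and nonzero. The pair $(W,\Xi(\Phi_0^\eps))$ converges in law to $(W,\Xi)$, where the conditional law of $\Xi$ given $W$ is $\Pi_{\ZZ(\Phi_0^0)}$.
\end{proposition}

\begin{proof}
\emph{Step 1: comparison with the Dirichlet field.} By the Markov property, $\Phi_0^\eps=h_\eps'+H_\eps$ on $\Lambda$, where $h'_\eps$ has covariance $(-\Delta_\Lambda^\eps+1)^{-1}$ and $H_\eps$ is independent of it. Let $X_\eps$ be a centred Gaussian field, independent of $W$, with covariance $(-\Delta_\Lambda^\eps)^{-1}-(-\Delta_\Lambda^\eps+1)^{-1}$. Then $h_\eps=h_\eps'+X_\eps$ is the field of Theorem~\ref{thm:BL}, and
\[
\Phi_0^\eps=h_\eps+S_\eps\ \text{ on }\Lambda,\qquad S_\eps=H_\eps-X_\eps .
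\]
The covariances of $X_\eps$ and $H_\eps$ are bounded and Lipschitz on compact subsets of $\Lambda\times\Lambda$, uniformly in $\eps$. For $X_\eps$, this holds because the coefficients of its covariance in the sine basis are $O(|k|^{-4})$. For $H_\eps$, expand the periodic and Dirichlet Green functions of $A$ by the method of images. The direct terms cancel, and the other terms are values of the Green function on $\eps\Z^2$ away from its singularity. There the Green function and its gradient are uniformly bounded and decay exponentially.

By Kolmogorov's criterion, the interpolated fields $S_\eps$ are tight in $C(\Lambda)$. Pass to a subsequence along which
\[
(W,S_\eps,\Xi(h_\eps))\to(W,S,\Xi')\quad\text{in law}.
\]
Then $(W,S)$ is centred Gaussian, and $h=\Phi_0^0-S$ is a continuum Dirichlet GFF on $\Lambda$.

\emph{Step 2: the conditional law of $\Xi'$.} Let $\ell_\eps=W(f)+\sum_ja_jS_\eps(y_j)$, where $f\in C_c^\infty(\Omega\times(0,\infty))$ and the sum is finite. Let $\ell$ be the corresponding variable in the limit. The functions
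\[
u_\eps(x)=\E[h_\eps(x)\ell_\eps]=\E[\Phi_0^\eps(x)W(f)]+\sum_ja_j\E[H_\eps(x)H_\eps(y_j)]-\E[S_\eps(x)\ell_\eps]
\]
are locally bounded and equicontinuous. So they converge locally uniformly to $u=\E[h\ell]$. For bounded continuous $G$, the Cameron--Martin formula gives
\[
\E\big[e^{\ell_\eps-\E\ell_\eps^2/2}\,G(\Xi(h_\eps))\big]=\E\,G(\tau_{u_\eps}\Xi(h_\eps)).
\]
Let $\eps\to0$, and use Theorem~\ref{thm:BL}, \eqref{e:tau}, \eqref{e:Zshift} and the Cameron--Martin formula again:
\[
\E\big[e^{\ell-\E\ell^2/2}G(\Xi')\big]=\E\,\Pi_{e^{\alpha u}\ZZ(h)}(G)=\E\,\Pi_{\ZZ(h+u)}(G)=\E\big[e^{\ell-\E\ell^2/2}\,\Pi_{\ZZ(h)}(G)\big].
\]
The variables $e^\ell$ span a dense subspace of $L^2(\sigma(W,S))$. Hence $\Xi'$ has law $\Pi_{\ZZ(h)}$ given $(W,S)$.

On $\Lambda$ we have $\Xi(\Phi_0^\eps)=\tau_{S_\eps}\Xi(h_\eps)$. This converges to $\tau_S\Xi'$, whose conditional law is $\Pi_{e^{\alpha S}\ZZ(h)}=\Pi_{\ZZ(\Phi_0^0)}$. The last expression depends only on $W$, and not on the subsequence. This proves the proposition with $\Lambda$ in place of $\Omega$.

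\emph{Step 3: the whole torus.} Finitely many translates of $[\frac14,\frac34]^2$ cover $\Omega$. By translation invariance, $\ZZ(\Phi_0^0)$ therefore exists on $\Omega$ and is finite. Similarly, for each $y$, the number $\mathcal K_\eps$ of points of $\Xi(\Phi_0^\eps)$ above height $y$ is tight.

Translation invariance also bounds the probability that one of these points lies within distance $\delta$ of $\Omega\setminus\Lambda$ by
\[
\PP(\mathcal K_\eps>K)+O(K(\delta+\eps))\qquad\text{for every }K.
\]
Finally, a finite measure charges at most countably many horizontal or vertical lines. By stationarity, $\ZZ(\Phi_0^0)$ almost surely gives no mass to $\Omega\setminus\Lambda$. The convergence thus extends from $\Lambda$ to $\Omega$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:ext} and~\ref{thm:max}(i)}

Since $W$ does not depend on $\eps$, the convergence in Proposition~\ref{prop:stable} holds jointly with any $W$-measurable random variable. By Proposition~\ref{prop:shift}(iv), it holds jointly with $(\cR^\eps,\Theta_0^\eps,\Psi_0^\eps)$. Also $\Xi(\Psi_0^\eps)=\tau_{\Theta_0^\eps}\Xi(\Phi_0^\eps)$.

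By \eqref{e:Zshift}, $\ZZ(\Psi_0^0)=e^{\alpha\Theta_0^0}\ZZ(\Phi_0^0)$ exists in $\PP$-probability, hence in $\QQ^0$-probability, and it is finite and nonzero. For bounded continuous $G$, Proposition~\ref{prop:shift}(iii) and \eqref{e:tau} give
\[
\E\,G\big(\Phi^{\SG_\eps},\Xi(\Phi^{\SG_\eps})\big)=\E\big[\cR^\eps G(\Psi_0^\eps,\Xi(\Psi_0^\eps))\big]\longrightarrow\E\Big[\cR^0\!\int G(\Psi_0^0,\Xi)\,\Pi_{\ZZ(\Psi_0^0)}(d\Xi)\Big].
\]
This is Theorem~\ref{thm:ext}.

The set $\Omega\times[y,\infty]$ is compact, the limit process almost surely has no point at height $y$, and the top of the $i$-th cluster is $h_i$. Therefore
\[
\PP\big(\max\Phi^{\SG_\eps}-m_\eps\le y\big)\to\E\exp\big(-\bar c\,\alpha^{-1}\ZZ^\SG(\Omega)\,e^{-\alpha y}\big),
\]
which is Theorem~\ref{thm:max}(i). \qed

\section{Optimality}\label{sec:sharp}

\subsection{The range of $\beta$: proof of Theorem~\ref{thm:max}(ii)}\label{sec:super}

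In this subsection we use lattice units. Thus $(\cdot,\cdot)$ is the unweighted $\ell^2$ product and $\mathsf C=(-\Delta+\eps^2)^{-1}$, with $\Delta$ the unit lattice Laplacian. The activity $a=2|z|\eps^{2-b}$ is at least $2|z|$, because $b\ge2$.

\emph{Step 1: the gas of charges.} Write $e^{a\cos u}=\sum_{j\in\Z}I_j(a)e^{iju}$, with the Bessel functions $I_j$. Let $\sigma\in\Z^{\Omega_\eps}$ have law proportional to $e^{-\beta(\sigma,\mathsf C\sigma)/2}\prod_xI_{\sigma_x}(a)$, and let $\mathsf F(g)=\E e^{i\rb(\sigma,g)}$. For complex $f$, Gaussian integration gives
\begin{equation}\label{e:dual}
\E e^{(f,\Phi^{\SG_\eps})}=e^{(f,\mathsf Cf)/2}\,\frac{\mathsf F(\mathsf Cf+g_0)}{\mathsf F(g_0)},
\end{equation}
where $g_0=0$ if $z<0$ and $g_0\equiv\pi/\rb$ if $z>0$.

We draw two consequences from the case $z<0$ of \eqref{e:dual}. For real $f$, the left side is at least $1$ by Jensen's inequality. Taking $\mathsf Cf\equiv\pi/\rb$ shows that $\mathsf F(g_0)\ge e^{-\pi^2/2\beta}$ for either sign of $z$. For imaginary $f$, the left side has modulus at most $1$, which gives
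\begin{equation}\label{e:subg}
\E e^{\rb(\sigma,g)}\le e^{(g,\mathsf C^{-1}g)/2}\qquad\text{for real }g.
\end{equation}

\emph{Step 2: independent dipoles.} Fix a set $\mathsf E$ of disjoint oriented edges. For $e=(x,y)\in\mathsf E$ put $(\mathsf dg)_e=g(x)-g(y)$, $n_e=\sigma_x$ and $Q_e=\sigma_x+\sigma_y$. Write $\sigma=\sigma^0+\mathsf d^*n$, so that $\sigma^0$ records $Q$ and the charges not covered by $\mathsf E$. The matrix $P=\mathsf d\mathsf C\mathsf d^*$ satisfies $0\le P\le1$. Let $\xi$ be an independent centred Gaussian vector with covariance $2-P$, and set
\[
k=\rb\,(2n-\mathsf d\mathsf C\sigma)+\xi=\rb\,\big((2-P)n-\mathsf d\mathsf C\sigma^0\big)+\xi .
\]
In the joint density of $(\sigma^0,n,k)$, the terms $(n,Pn)$ and $(n,\mathsf d\mathsf C\sigma^0)$ cancel. Given $(\sigma^0,k)$, the $n_e$ are therefore independent, with weights
\[
I_{n_e}(a)\,I_{Q_e-n_e}(a)\,e^{-\beta n_e^2+\rb\,n_ek_e}.
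\]

By \eqref{e:subg}, $\mathsf C^{-1}\le9$ and $P\le1$, we have $\E e^{(u,Q)+(u',k)}\le e^{C(u,u)+C(u',u')}$. Call $e$ \emph{bad} if $|Q_e|+|k_e|>K$. For $K$ large, a Chernoff bound and a union bound over signs give
\[
\PP(\text{all edges of }\mathsf S\text{ are bad})\le2^{-\#\mathsf S}\qquad\text{for every }\mathsf S\subset\mathsf E.
\]
One has $I_j(a)\le I_0(a)$, and $\inf_{a\ge2|z|}I_j(a)/I_0(a)>0$ for each $j$. So on an edge that is not bad, the values $n_e=0$ and $n_e=1$ both have conditional probability bounded below. With $w_e=1-\cos(\rb(\mathsf dg)_e)$ and $c>0$ small, it follows that
\[
|\mathsf F(g)|\le\E\prod_{e\in\mathsf E}\big(1-cw_e+cw_e\mathbf 1_{e\text{ bad}}\big)\le\prod_{e\in\mathsf E}(1-cw_e/2).
\]
All edges of the torus can be partitioned into at most seven such sets $\mathsf E$. Choosing the best one gives $|\mathsf F(g)|\le\exp(-c'\sum_ew_e)$, with the sum now over all edges.

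\emph{Step 3: conclusion.} Take $g=\alpha\mathsf C(x,\cdot)+g_0$. The gradient of $\mathsf C(x,\cdot)$ is $O(1/(1+r))$ at lattice distance $r$ from $x$. The sum of its squares is $\mathsf C(x,x)+O(1)=\frac1{2\pi}\log(1/\eps)+O(1)$. Hence $\sum_ew_e\ge c\log(1/\eps)-O(1)$.

By \eqref{e:dual}, $\E e^{\alpha\Phi^{\SG_\eps}(x)}\lesssim\eps^{-2+c''}$ for some $c''>0$. Therefore
\[
\PP(\max\Phi^{\SG_\eps}>y)\lesssim\eps^{-4+c''}e^{-\alpha y}.
\]
Since $\alpha m_\eps\sim4\log(1/\eps)$, any $\eta<c''/4$ works. \qed

\subsection{The H\"older exponent: proof of Theorem~\ref{thm:coupling}(ii)}

Here $\eps=0$ and $1\le b<2$. Let $\rho_r$ be a smooth, even, nonnegative mollifier supported at scale $r$, and let
\[
T_r(\varphi)=\int\cos(\rb\,\rho_r*\varphi)\,dx,\qquad
\theta_r=\begin{cases}r^\gamma,&b>1,\\r\log(1/r),&b=1.\end{cases}
\]
We prove two statements as $r\to0$.
\begin{itemize}
\item[(A)] For any random $g$, $T_r(\Phi^\GFF+g)/\theta_r\to0$ in probability on the event $\{g\in\cC^s\}$.
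\item[(B)] There is $c>0$ such that $\PP(|T_r(\Phi^\SG)|\ge c\theta_r)\to1$.
\end{itemize}
Taking $g=\Phi^\Delta$ then proves the theorem.

\emph{Proof of \textup{(A)}.} Choose $s'\in(\gamma,s)$, with $s'<1$ if $b>1$. On the event in question, $e^{i\rb\rho_r*g}$ is bounded in $H^{s'}$ uniformly in $r$. The kernel of $(1-\Delta)^{-s'}$ is $O(1+|x|^{2s'-2})$, so Lemma~\ref{lem:cov}(iii) gives
\[
\E\|e^{i\rb\rho_r*\Phi^\GFF}\|^2_{H^{-s'}}\lesssim\int(1+|x|^{2s'-2})(1\wedge r/|x|)^{2b}dx .
\]
This is $O(r^{2s'})$ if $b>1$ and $O(r^2\log(1/r))$ if $b=1$. In both cases it is $o(\theta_r^2)$, and (A) follows by duality.

\emph{Proof of \textup{(B)}.} Since $\QQ$ is equivalent to $\PP$, it suffices to consider $\Psi_0$ under $\PP$. Let $a_t=\exp(-\frac\beta2\langle\rho_r,c_{0,t}\rho_r\rangle)$. Then
\[
a_t\asymp(1\wedge r/t)^b\quad(t\le1),\qquad a_\infty\asymp r^b,\qquad\int_0^1a_tt^{\gamma-1}dt\asymp\theta_r .
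\]
The normalised measure $a_tt^{\gamma-1}dt$ on $[0,1]$ concentrates at $0$ as $r\to0$.

The function $a_tT_r$ is annihilated by $\partial_t-\frac12\Delta_{\dot c_t}$. We apply It\^o's formula to $a_tT_r(\Psi_t)$ on $[0,1]$. The term at $t=1$ is $O(r^b)=o(\theta_r)$. The martingale has variance $O(\int_0^1a_t^2t\,dt)=o(\theta_r^2)$. By \eqref{e:leading}, replacing $\Gamma_t$ by $\dot c_t\nabla V_t^1$ changes the drift term by $o(\theta_r)$. Thus, with an error in $L^1(\PP)$,
\begin{equation}\label{e:Tr}
T_r(\Psi_0)=-2\beta\int_0^1a_tz_tI_t(\Psi_t)\,dt+o(\theta_r),
\end{equation}
where $k_t=\rho_r*\dot c_t$ and
\[
I_t(\varphi)=\iint k_t(x-y)\sin(\rb\,\rho_r*\varphi(x))\sin(\rb\,\varphi(y))\,dx\,dy .
\]
Note that $\|k_t\|_1\lesssim t$ and that $k_t$ has range $O(t+r)$. We claim that
\begin{equation}\label{e:lln}
t^{-1}\E|I_t(\Psi_t)-J_t|\to0\quad\text{as }t+r\to0,\qquad
J_t=\frac12\int k_t(x)\,\E\cos\big(\rb(\rho_r*\Phi_t(x)-\Phi_t(0))\big)dx .
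\end{equation}

Let $t'=\sqrt{t+r}$. By Proposition~\ref{prop:shift}(i), we may replace $\Psi_t$ by $\Psi_{t'}+\zeta_{t,t'}$. Given $\cF^{t'}$, the field $\zeta_{t,t'}$ has range $3t'$, so the conditional variance of $t^{-1}I_t$ is $O(t'^2)$. For the conditional mean, write the product of sines as half the cosine of the difference minus half the cosine of the sum. The sum contributes $o(1)$, since $\rho_r*\zeta_{t,t'}(x)+\zeta_{t,t'}(y)$ has variance at least $4c_{t+r,t'}(0)-O(1)\to\infty$. In the difference, $\rho_r*\Psi_{t'}(x)-\Psi_{t'}(y)$ is $O((t+r)/t')=o(1)$ in $L^2(\PP)$, and the same is true of $\Phi_{t'}$. This proves \eqref{e:lln}.

We may therefore replace $I_t(\Psi_t)$ by $J_t$ in \eqref{e:Tr}. By \eqref{e:zt},
\[
2\beta a_tz_tJ_t=z_\infty a_\infty\int\beta k_t\,e^{\beta\rho_r*c_{t,\infty}}dx=-z_\infty a_\infty\,\partial_t\int e^{\beta\rho_r*c_{t,\infty}}dx .
\]
The main term of \eqref{e:Tr} is thus
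\[
-z_\infty a_\infty\int\big(e^{\beta\rho_r*c_{0,\infty}}-e^{\beta\rho_r*c_{1,\infty}}\big)dx .
\]
Its modulus is comparable to $r^b\int(|x|\vee r)^{-2b}dx\asymp\theta_r$. This proves (B). \qed

\subsection{Unbounded difference: proof of Theorem~\ref{thm:coupling}(iii)}

Here $3/2<b<2$. Let $g(x)=\lambda\cos(2\pi x_1)$ and $\cZ(g)=\E e^{-v_0(\Phi_0+g)}$. We show that, for all large $\lambda$,
\begin{equation}\label{e:ratio}
\limsup_{\eps\to0}\ \log\frac{\cZ(g)}{\cZ(0)}\le-c\lambda^{2b-2}.
\end{equation}
This suffices. Indeed, the Cameron--Martin formula and Fatou's lemma then give
\[
\log\E e^{\langle Ag,\Phi^\SG\rangle}\le\tfrac12\langle g,Ag\rangle-c\lambda^{2b-2}.
\]
A coupling with bounded difference would make the left side at least $\frac12\langle g,Ag\rangle-O(\lambda)$. That is impossible, since $2b-2>1$.

Set $\ell=L/\lambda$. We choose $L$ large, then $\lambda$ large, and then $\eps$ small. The constants below depend on none of these. Note that $\ell^{2\gamma-2}=\ell^{2-2b}$.

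For $t\le\ell$ we have $N_t(x,g)\lesssim L$, which is much smaller than $M_t$. The proofs of Proposition~\ref{prop:shift}(ii) and \eqref{e:girs} therefore apply to $\Psi_t=\Phi_t+g-\int_t^\ell\Gamma_s(\Psi_s)ds$ on $[0,\ell]$. They give
\[
\cZ(g)=e^{-\int_0^\ell e_tdt}\,\E e^{Y_\ell-V_\ell(\Phi_\ell+g)},\qquad\E e^{3|Y_\ell|}\lesssim1,
\]
and likewise with $0$ in place of $g$.

Proposition~\ref{prop:pert} and \eqref{e:gauss} give $\E V_\ell(\Phi_\ell)\le C\ell^{2-2b}$. The process $V_t^1(\Phi_t+g)$, $t\ge\ell$, is a martingale with bounded mean. Its quadratic variation is at most $C+C\int_\ell^1t^{1-2b}dt\lesssim\ell^{2-2b}$, so $\log\E e^{-3V^1_\ell(\Phi_\ell+g)}\lesssim\ell^{2-2b}$. The terms of order $j\ge3$ in $V_\ell$ are $O(\ell^{2-2b})$ by the cutoff and \eqref{e:M}. Applying Jensen's inequality to $\cZ(0)$ and H\"older's inequality to $\cZ(g)$, we obtain
\begin{equation}\label{e:second}
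\log\frac{\cZ(g)}{\cZ(0)}\le C\ell^{2-2b}+\frac13\log\E\exp\Big(-3\int(\chi_\ell U_\ell^2)(x,\Phi_\ell+g)\,dx\Big).
\end{equation}

Evaluating \eqref{e:rec} for $j=2$ gives
\begin{multline*}
U_\ell^2(x,\varphi)=z_\ell^2\int\Big[\big(e^{\beta c_{0,\ell}(x-y)}-1\big)\big(1-\cos(\rb(\varphi(x)-\varphi(y)))\big)\\
+\big(1-e^{-\beta c_{0,\ell}(x-y)}\big)\cos(\rb(\varphi(x)+\varphi(y)))\Big]dy .
\end{multline*}
By Lemma~\ref{lem:cov}(i) and (iii), for real $\varphi$,
\begin{equation}\label{e:U2}
U_\ell^2(x,\varphi)\ge-C\ell^{2-2b}+c\int_{\eps\le|y-x|\le\ell}\frac{1-\cos(\rb(\varphi(x)-\varphi(y)))}{|x-y|^{2b}}\,dy .
\end{equation}

Fix $\theta>0$ with $14\theta\rb\le\pi$, and a small constant $\eta>0$. Call $x$ \emph{good} if $|\sin(2\pi x_1)|\ge1/2$ and $N_\ell(x,\Phi_\ell)\le\eta L$. At a good point, $\chi_\ell(x,\Phi_\ell+g)=1$. By \eqref{e:sob}, also $|\partial\Phi_\ell|\lesssim\eta\lambda$ within distance $\ell$ of $x$. Consider the points $y$ with
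\[
|y_2-x_2|\le|y_1-x_1|\in[\theta/\lambda,2\theta/\lambda].
\]
If $\eta$ is small enough, $\varphi=\Phi_\ell+g$ satisfies $\theta\le|\varphi(x)-\varphi(y)|\le14\theta$ at these points. So the integral in \eqref{e:U2} is at least $c\lambda^{2b-2}$ at every good point.

The set $\{|\sin(2\pi x_1)|\ge1/2\}$ has measure $2/3+o(1)$. If the good points have measure less than $1/4$, then
\[
\Big(\ell^{-2}\int N_\ell(x,\Phi_\ell)^2dx\Big)^{1/2}\ge\frac{\eta L}{2\ell}.
\]
The left side has mean $O(1/\ell)$, and it is Lipschitz with constant $O(1)$ by \eqref{e:lip}. For $L$ large, this event has probability at most $e^{-\ell^{-2}}$.

The expectation in \eqref{e:second} is therefore at most $e^{C\ell^{2-2b}}(e^{-c\lambda^{2b-2}}+e^{-\ell^{-2}})$. Since $2b-2<2$, we conclude that for large $\lambda$
\[
\log\frac{\cZ(g)}{\cZ(0)}\le(CL^{2-2b}-c)\lambda^{2b-2}.
\]
Choosing $L$ large proves \eqref{e:ratio}. \qed

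\appendix
\section{Covariance estimates}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:cov}]
Fix an even Schwartz function $f\ge0$ whose Fourier transform is supported in $[-1,1]$, normalised by $\int_0^\infty uf(u)\,du=1$. The multiplier $\hat A(k)$ of $A$ satisfies $\hat A(k)\asymp(1+|k|)^2$ and $\eps^2\hat A\le9$. For $\eps>0$, define $\vartheta(k)\in(0,\pi/3]$ by $2\sin(\vartheta/2)=\eps\hat A^{1/2}/3$. Let $\dot c_t$ have multiplier
\[
t\sum_{j\in\Z}f\big(3t(\vartheta-2\pi j)/\eps\big)\quad(\eps>0),\qquad tf(t\hat A^{1/2})\quad(\eps=0).
\]
The identity $\sum_j(\vartheta-2\pi j)^{-2}=(2\sin(\vartheta/2))^{-2}$ shows that the integral over $t$ is $1/\hat A$. Convergence of the multipliers as $\eps\to0$ is immediate.

By Poisson summation, the lattice multiplier is an even trigonometric polynomial in $\vartheta$ of degree at most $3t/\eps$. It is therefore a polynomial of that degree in $\cos\vartheta=1-\eps^2\hat A/18$. This gives (i) for $\eps>0$, and for $\eps=0$ by passing to the limit.

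For $t\ge\eps$, (ii) follows from the decay of $f$ and from $|\vartheta-2\pi j|/\eps\gtrsim(1+|j|)(1+|k|)$. For $t<\eps$ the sum over $j$ is $O(\eps/t)$, which gives (ii) because $\eps|k|\lesssim1$.

By (ii), the multiplier of $c_{t,\infty}$ is $1/\hat A+O(\bar t^2)$ for $|k|\le1/\bar t$, and $O(\bar t^{-2}|k|^{-4})$ otherwise. Moreover, $1/\hat A=(1+k_1^2+k_2^2)^{-1}+O(\eps^2)$. Summing over $k\in2\pi\Z^2$ in the dual torus gives (iii) at $x=0$. The bound $|\partial c_{t,\infty}|\lesssim1/\bar t$ extends it to $|x|\le3\bar t$. For larger $|x|$, use $c_{t,\infty}(x)=c_{|x|/3,\infty}(x)$, which follows from (i).

Finally, $\sum_k(1+k_1^2+k_2^2)^{-1}+\frac1{2\pi}\log\eps$ converges by comparison with an integral. Up to $o(1)$, the sum of $1/\hat A-(1+k_1^2+k_2^2)^{-1}$ is a Riemann sum of the bounded function $(4-2\cos p_1-2\cos p_2)^{-1}-(p_1^2+p_2^2)^{-1}$ on $[-\pi,\pi]^2$. This proves the second statement in (iv).
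\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BG} N.~Barashkov and M.~Gubinelli. The $\Phi^4_3$ measure via Girsanov's theorem. \emph{Electron. J. Probab.} 26, 2021.
\bibitem{BGH} N.~Barashkov, T.~Gunaratnam and M.~Hofstetter. Multiscale coupling and the maximum of $P(\phi)_2$ models on the torus. \emph{Commun. Math. Phys.} 404, 2023.
\bibitem{Bau} R.~Bauerschmidt. A simple method for finite range decomposition of quadratic forms and Gaussian fields. \emph{Probab. Theory Related Fields} 157, 2013.
\bibitem{BB} R.~Bauerschmidt and T.~Bodineau. Log-Sobolev inequality for the continuum sine-Gordon model. \emph{Comm. Pure Appl. Math.} 74, 2021.
\bibitem{BH} R.~Bauerschmidt and M.~Hofstetter. Maximum and coupling of the sine-Gordon field. \emph{Ann. Probab.} 50, 2022. arXiv:2009.09664.
\bibitem{BGN} G.~Benfatto, G.~Gallavotti and F.~Nicol\`o. On the massive sine-Gordon equation in the first few regions of collapse. \emph{Commun. Math. Phys.} 83:387--410, 1982.
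\bibitem{BGL} M.~Biskup, S.~Gufler and O.~Louidor. Near-maxima of the two-dimensional discrete Gaussian free field. arXiv:2010.13939.
\bibitem{BL18} M.~Biskup and O.~Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330:589--687, 2018.
\bibitem{BL20} M.~Biskup and O.~Louidor. Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field. \emph{Commun. Math. Phys.} 375:175--235, 2020.
\bibitem{BRV} B.~Bonnefont, H.~Rajam\"aki and V.~Vargas. Probabilistic ultraviolet renormalization of the two-dimensional sine-Gordon model. arXiv:2610.32927.
\bibitem{BDZ} M.~Bramson, J.~Ding and O.~Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69:62--123, 2016.
\bibitem{BK} D.~Brydges and T.~Kennedy. Mayer expansions and the Hamilton--Jacobi equation. \emph{J. Statist. Phys.} 48:19--49, 1987.
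\bibitem{DH} J.~Dimock and T.~Hurd. Sine-Gordon revisited. \emph{Ann. Henri Poincar\'e} 1:499--541, 2000.
\bibitem{DRSV} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas. Renormalization of critical Gaussian multiplicative chaos and KPZ relation. \emph{Commun. Math. Phys.} 330, 2014.
\bibitem{GS} C.~Garban and A.~Sep\'ulveda. Quantitative bounds on vortex fluctuations in $2d$ Coulomb gas and maximum of the integer-valued Gaussian free field. arXiv:2012.01400.
\bibitem{GM} M.~Gubinelli and S.-J.~Meyer. The FBSDE approach to sine-Gordon up to $6\pi$. arXiv:2401.13648.
\bibitem{Hof} M.~Hofstetter. Extreme local extrema of the sine-Gordon field. arXiv:2111.04842.
\bibitem{JS} J.~Junnila and E.~Saksman. Uniqueness of critical Gaussian chaos. \emph{Electron. J. Probab.} 22, 2017.
\bibitem{LRV} H.~Lacoin, R.~Rhodes and V.~Vargas. A probabilistic approach of ultraviolet renormalisation in the boundary sine-Gordon model. arXiv:1903.01394.
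\bibitem{Meyer} S.-J.~Meyer. An FBSDE construction of the sine-Gordon EQFT for $\beta^2<\frac67\,8\pi$ and perturbative renormalization in the full subcritical regime. arXiv:2607.20632.
\bibitem{NRS} F.~Nicol\`o, J.~Renn and A.~Steinmann. On the massive sine-Gordon equation in all regions of collapse. \emph{Commun. Math. Phys.} 105:291--326, 1986.
\bibitem{Pel} Pelai\v c, 2025, as described in \cite[Section~1]{BRV} and \cite[Section~1]{Radu}.
\bibitem{Pow} E.~Powell. Critical Gaussian chaos: convergence and uniqueness in the derivative normalisation. arXiv:1704.06058.
\bibitem{Radu} A.~F.~Radu. Log-Sobolev inequality for the sine-Gordon model in the subcritical regime. arXiv:2611.01403.
\end{thebibliography}

\end{document}
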